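\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{\bf Edge statistics of random matrices with few random parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the extreme eigenvalues of $N\times N$ matrices $H=m^{-1/2}\sum_{k\le m}g_kA_k$, where the number $m$ of independent Gaussian variables may be an arbitrarily small power of $N$. Under a deterministic mixing condition on the $A_k$, we prove that after one random number is subtracted, the largest eigenvalues converge on the scale $N^{-2/3}$ to the Airy point process. This applies to sums of $2^{\eps n}$ random Pauli strings on $n$ qubits, where it gives the limiting law of the ground state gap, and to weighted random Cayley operators in irreducible representations. The proof follows renormalized resolvent chains along a matrix Brownian motion with only $m$ degrees of freedom, until the remaining time is close to $N^{-1/3}$, the relaxation time of Dyson Brownian motion at the edge.
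\end{abstract}

\section{Introduction}

The largest eigenvalues of the Gaussian Unitary Ensemble (GUE) fluctuate on the scale $N^{-2/3}$. They converge to the Airy point process, whose top point has the Tracy--Widom law \cite{TW}. The same limit, or its real symmetric analog, is known for Wigner matrices \cite{Sos,EYY}, matrices with decaying correlations \cite{AEKS}, sparse random matrices \cite{HLY,HY} and random regular graphs \cite{HMY}. Many of the proofs have three steps: a local law, the relaxation of Dyson Brownian motion (DBM), and a comparison argument. Landon and Yau \cite{LY} settled the second step for general initial data. They showed that DBM started from a regular square root edge reaches equilibrium there in time $N^{-1/3+\eps}$. Bourgade and Huang \cite{BH} recently gave another route, based on a characterization of the limit by loop equations. Either route requires an analysis of the model at hand on scales close to the eigenvalue spacing.

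The ensembles just listed contain at least as many random variables as eigenvalues. Their analysis depends on this, since it proceeds by resampling an entry, a row or a few edges. The Hamiltonians of many-body systems are different. They have far fewer couplings than eigenvalues, and each coupling multiplies an operator of full rank. A basic example is the sparse Pauli model of Chen, Dalzell, Berta, Brand\~ao and Tropp \cite{CDBBT}, which we consider with Gaussian couplings:
\begin{equation}\label{eq:pauli}
H=\frac1{\sqrt m}\sum_{k=1}^m g_kP_k,\qquad N=2^n .
\end{equation}
Here the $P_k$ are independent and uniform in $\{I,X,Y,Z\}^{\otimes n}$.

Rigorous work on such models concerns scales far above the eigenvalue spacing. For \eqref{eq:pauli} with random signs as couplings, the semicircle law and the norm were obtained in \cite{CDBBT}, and the fluctuations of the global density were analyzed in \cite{DKS}. For the Sachdev--Ye--Kitaev (SYK) model, the leading order of the ground state energy was found in \cite{He,BKM} (see also \cite{BKNPW}), and \cite{BC} proves a local law on scales that are inverse powers of $\log N$. The intrinsic freeness theory of \cite{BBvH} locates the edge of very general Gaussian matrices, but its error parameter is small only when $m\gg N$. In the physics literature, Altland et al.\ \cite{Alt} describe how, in systems with few parameters, collective fluctuations wash out the Airy structure of the averaged density of states. This leaves the question of what the edge of a single sample looks like.

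We answer this question when $m\ge N^\eps$, for any $\eps>0$. Our main result is that the collective fluctuations only translate the edge. Once a single random number is subtracted, the extreme eigenvalues have the same limit as those of the GUE. In particular, the gap above the ground state of \eqref{eq:pauli} is of order $2^{-2n/3}$ and has the GUE limit law. The theorem holds for every deterministic family of matrices that satisfies a mixing condition. To our knowledge, Airy statistics had not been proved for any model of this kind with fewer couplings than eigenvalues. The closest earlier results are those on sparse Erd\H{o}s--R\'enyi graphs \cite{HLY,HK,Lee,HY}, from which we take the idea of centering at a random edge. Those graphs have at least $N^{1+\eps}$ independent edges.

We realize $H$ as the endpoint of a matrix Brownian motion $H_u$, $0\le u\le1$, and follow traces of products of resolvents along characteristics. This method was developed for single resolvents in \cite{HL,vSW}, and for products of resolvents in \cite{CEH,YY,YaY} among other works. Two new difficulties arise here.

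The first is that the spectrum moves as a whole by about $m^{-1/2}$, which is much more than the scales we need to resolve. Products of resolvents have collective parts of the same kind. We remove all of them at once by letting the spectral parameter depend on the matrix. When the remaining time is $t$, we define it by $N^{-1}\Tr(z-H_u)^{-2}=1/t$. This is the equation that locates the edge of the free convolution in \cite{LY}. We impose it also in the presence of external sources, as an identity of noncommutative power series. The coefficients of the resulting resolvent are called \emph{chains}. Under GUE noise, traces of products of chains obey a stable triangular system of equations.

The second difficulty is that our noise is not close to GUE noise in the sense that one would like. If $\Pi$ is the projection onto the span of $P_1\psi,\dots,P_m\psi$, then $m^{-1}\sum_kP_k\Pi P_k$ has norm one, while its GUE counterpart has norm at most $m/N$. Effects of this kind could create outliers at any scale. In our equations, the difference of the two generators inserts a pair of matrices, or \emph{line}, into a trace, and it comes with no small factor. We close the resulting hierarchy by a combinatorial argument. If all short expressions with one line are slightly small, then expressions with very many lines are smaller than a large power of $N$ (Proposition \ref{prop:many}). The hierarchy can therefore be truncated, and solving it improves the bounds on the short expressions.

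The paper is organized as follows. Section \ref{sec:main} defines the model and states the main theorem and a local law. In Section \ref{sec:dbm} we compute the evolution of the chains. Section \ref{sec:univ} deduces the main theorem from the local law. Section \ref{sec:many} bounds expressions with many lines, and Section \ref{sec:ll} proves the local law. The appendices contain a combinatorial lemma, a steepest descent calculation and the verification of the examples.

\subsection{Asymptotic notation}

All limits are taken as $N\to\infty$. We write $\tr=N^{-1}\Tr$. We denote the operator norm by $\|B\|$, and set $\|B\|_2^2=\tr B^*B$ and $\|B\|_{\HS}^2=\Tr B^*B$. An event holds with overwhelming probability if its probability is at least $1-N^{-D}$ for every $D$ and all large $N$. We write $X\prec Y$ if, for every $c>0$, we have $|X|\le N^cY$ with overwhelming probability. Implicit constants in $O(\cdot)$ may depend on all $N$-independent parameters. The letter $C$ denotes an absolute constant, which may change from line to line.

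\section{Definition of model and main results}\label{sec:main}

Let $\A$ be a set of $N\times N$ Hermitian matrices, which we call \emph{letters}. We assume $|\A|\le N^{O(1)}$ and $\max_{A\in\A}\|A\|=O(1)$. Given a probability measure $\mu$ on $\A$ and independent standard real Gaussians $g_A$, let
\begin{equation}\label{eq:model}
H=\sum_{A\in\A}\sqrt{\mu(A)}\,g_A\,A .
\end{equation}
We denote the eigenvalues of $H$ by $\lambda_1\ge\dots\ge\lambda_N$ and its normalized eigenvectors by $\psi_i$. We assume that $\A$ also carries a probability measure $\mu_0$ for which \eqref{eq:model} is a GUE matrix. This means that either of the following equivalent identities holds for all matrices $B$:
\begin{equation}\label{eq:gue}
\sum_A\mu_0(A)\,ABA=\tr B,\qquad \sum_A\mu_0(A)\tr(AB)\,A=N^{-2}B .
\end{equation}
Throughout, $\nu:=\mu-\mu_0$.

\begin{defn}\label{def:mix}
Let $0<\eps\le1$ and $\delta:=N^{-\eps}$. We say that $\mu$ is $\eps$-mixing if the following hold.
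\begin{enumerate}
\item $\|\sum_A\nu(A)A\otimes A\|+\|\sum_A\nu(A)A\otimes A^T\|=O(\delta)$.
\item For each fixed $k\ge0$, $\|\sum_A\nu(A)\,AA_1\cdots A_kA\|=O(\delta)$ uniformly in $A_1,\dots,A_k\in\A$.
\end{enumerate}
\end{defn}

The first condition says that $\mu$ is a quantum expander with no approximate time-reversal symmetry. The second compares $\mu$ with $\mu_0$ on short products of letters only.

For a Hermitian matrix $V$ and $s>0$, let $z_s=z_s(V)$ be the unique number larger than $\lambda_1(V)$ such that
\begin{equation}\label{eq:z}
\tr G_s^2=\frac1s,\qquad G_s:=(z_s-V)^{-1}.
\end{equation}

\begin{thm}\label{thm:main}
Let $\mu$ be $\eps$-mixing, let $\eps_1>0$ be sufficiently small depending on $\eps$, and set
\[
t_*:=N^{-1/3+\eps_1},\qquad E(H):=z_{t_*}(H)-t_*^2/4 .
\]
For every fixed $k$,
\begin{equation}\label{eq:main}
\big(N^{2/3}(\lambda_i-E(H))\big)_{i=1}^k\ \Longrightarrow\ (\mathfrak a_i)_{i=1}^k ,
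\end{equation}
where $\mathfrak a_1>\mathfrak a_2>\cdots$ is the Airy point process of the GUE. Moreover, with probability tending to one there are numbers $c_A$ such that
\begin{equation}\label{eq:eth}
\max_{A\in\A}\ \max_{i,j\le k}\ \big|\langle\psi_i,A\psi_j\rangle-c_A\mathbf 1_{i=j}\big|\le N^{-1/2+2\eps_1}.
\end{equation}
\end{thm}

The following examples are verified in Appendix \ref{a:ex}. For Pauli strings $P,Q$ we write $PQ=\chi(P,Q)QP$ and $P^T=\chi_0(P)P$, where $\chi,\chi_0\in\{\pm1\}$.

\begin{cor}\label{cor:ex}
The conclusions of Theorem \ref{thm:main} hold in the following cases, for any $\eps>0$.
\begin{enumerate}
\item $H=m^{-1/2}\sum_{k\le m}g_kA_k$, where $N^\eps\le m\le N^{O(1)}$ and the $A_k$ are i.i.d.\ Hermitian matrices, independent of the $g_k$, with $\|A_k\|=O(1)$ and $\ee A_kBA_k=\tr B$ for all $B$.
\item $\A$ is the set of all Pauli strings and $\mu$ is a deterministic measure such that
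\[
\max_{Q\ne I}\Big|\sum_P\mu(P)\chi(P,Q)\Big|+\max_{Q}\Big|\sum_P\mu(P)\chi_0(P)\chi(P,Q)\Big|\le N^{-\eps}.
\]
\end{enumerate}
\end{cor}

\noindent{\bf Remark.}
\begin{enumerate}
\item The first case contains \eqref{eq:pauli}. By Schur's lemma it also contains $A_k=2^{-1/2}(e^{\ii\phi_k}\pi(\gamma_k)+e^{-\ii\phi_k}\pi(\gamma_k)^*)$. Here $\pi$ is any irreducible unitary representation of dimension $N$ of a finite or compact group, the $\gamma_k$ are Haar distributed, and the $\phi_k$ are uniform phases.
\item The gaps $N^{2/3}(\lambda_i-\lambda_{i+1})$ converge without any centering. Since $H$ and $-H$ have the same law, the results also hold at the bottom of the spectrum.
\item A random centering cannot be avoided. In \eqref{eq:pauli}, the length of the vector $(g_k)$ is independent of its direction, and it makes $\lambda_1$ fluctuate by order $m^{-1/2}$. This is much larger than $N^{-2/3}$ when $m\ll N^{4/3}$.
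\item We treat Gaussian couplings in the complex Hermitian symmetry class. The case $m=(\log N)^{O(1)}$ is not covered. Neither is the SYK model, which is not mixing in the above sense.
\end{enumerate}

\subsection{Renormalized resolvent chains}

Introduce formal variables $x_A$, $A\in\A$, which commute with matrices but not with each other. The trace $\tr$ acts on the coefficients of a formal series. There is a unique series $\bz_s$, with scalar coefficients and constant term $z_s$, such that
\begin{equation}\label{eq:formal}
\bG_s:=\Big(\bz_s-V-\sum_Ax_AA\Big)^{-1}\quad\text{satisfies}\quad\tr\bG_s^2=\frac1s .
\end{equation}
Indeed, a nonconstant coefficient of $\tr\bG_s^2$ equals $-2\tr G_s^3$ times the corresponding coefficient of $\bz_s$, plus terms that involve only coefficients of lower degree.

For a string of letters $\alpha=A_1\cdots A_r$ we write $|\alpha|=r$. The \emph{chain} $G_s[\alpha]$ is the coefficient of $x_{A_1}\cdots x_{A_r}$ in $\bG_s$. For example,
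\begin{equation}\label{eq:one}
G_s[\emptyset]=G_s,\qquad G_s[A]=G_s\Big(A-\frac{\tr G_s^3A}{\tr G_s^3}\Big)G_s .
\end{equation}
A chain is a multilinear expression in its letters, whose form depends only on $r$. Its adjoint is the chain of the reversed string. If $\partial_A$ denotes the derivative in $V$ in the direction $A$, then
\begin{equation}\label{eq:basic}
\tr G_s[A]G_s=0,\qquad \partial_AG_s[\alpha]=\sum_{\alpha=\alpha'\alpha''}G_s[\alpha'A\alpha''].
\end{equation}
The first identity is the linear term of \eqref{eq:formal}. The second holds by uniqueness, because an infinitesimal shift of $V$ in the direction $A$ is the same as a scalar shift of $x_A$.

\subsection{Loops and diagrams}

Let $B_A$ be independent standard Brownian motions, and let
\[
H_u:=\sum_A\sqrt{\mu(A)}\,B_A(u)\,A,\qquad 0\le u\le1-t_0,\qquad t_0:=t_*/10,\qquad d_0:=Nt_0^3 .
\]
We take $\eps_1$ so small that $\delta\le d_0^{-2}$. Chains are evaluated at $V=H_u$ unless we say otherwise. A \emph{scale} is a function of time of the form
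\[
s=a-u,\qquad a\in\{1\}\cup\{1+2^j:\ j\in\mathbb Z,\ N^{-1}\le2^j\le N\},
\]
and we set $\eta_s:=s^2a^{-3/2}$. This is the expected order of the distance from $z_s$ to the spectrum. At a fixed time, $1\le\eta_{s'}/\eta_s\le(s'/s)^2$ for $s\le s'$. The norms
\[
\|B\|_{(s)}:=\max\big(\eta_s\|B\|,\ \sqrt s\,\|B\|_2\big)
\]
increase with $s$. For $k\ge2$ they satisfy
\begin{equation}\label{eq:holder}
\|B_1B_2\|_{(s)}\le\eta_s^{-1}\|B_1\|_{(s)}\|B_2\|_{(s)},\qquad|\tr B_1\cdots B_k|\le s^{-1}\eta_s^{2-k}\prod_i\|B_i\|_{(s)} .
\end{equation}

Now fix a scale $t$ with $a\le2$, called the \emph{base scale}. Set
\[
\eta:=\eta_t,\qquad d:=N\eta^2/t\in[d_0,N],\qquad\tau:=d^{-1}\Tr .
\]
The number $d$ decreases in time. It is the expected order of the number of eigenvalues within distance $\eta$ of the edge. A \emph{normalized chain} is a matrix $b=\eta\,t^{|\alpha|/2}G_s[\alpha]$ with $s\ge t$. Its \emph{length} is $1+|\alpha|$. A \emph{loop} is an expression
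\begin{equation}\label{eq:loop}
\langle b_1\cdots b_k\rangle:=\varkappa\,\tau(b_1\cdots b_k),\qquad
\varkappa:=\begin{cases}1,&k=2,\\ s\eta_s/(t\eta),&k\ge3,\end{cases}
\end{equation}
where $s$ is the smallest of the scales $s_i$ of the $b_i$. By \eqref{eq:holder},
\begin{equation}\label{eq:loopbd}
|\langle b_1\cdots b_k\rangle|\le\prod_i t^{|\alpha_i|/2}\|G_{s_i}[\alpha_i]\|_{(s_i)} .
\end{equation}
The following loop equals $1$ at time $0$:
\[
X_s:=\langle(\eta G_s)^3\rangle=s\eta_s\tr G_s^3 .
\]
A loop with $k$ chains and $r$ letters has \emph{weight} $k+r/2-2$. It is \emph{trivial} if $(k,r)=(2,0)$, and \emph{exceptional} if $(k,r)=(2,1)$.

A \emph{diagram} $\Gamma$ is a product of nontrivial loops in which each letter is of one of three kinds.
\begin{itemize}
\item A \emph{fixed} letter is a given element of $\A$.
\item An \emph{open} letter is a variable in $\A$, equipped with the measure $\mu$ or $\mu_0$.
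\item The remaining letters are matched in pairs, called \emph{lines}. The two ends of a line are set equal to $A$ and summed against $\mu(A)$, $\mu_0(A)$ or $\nu(A)$. We speak of $\mu$-lines, $\mu_0$-lines and $\nu$-lines.
\end{itemize}
A diagram is a function of its open letters, and $\|\Gamma\|$ denotes its $L^2$ norm for the product of their measures. It is \emph{closed} if it has no open letters, and \emph{single-scale} if all its chains have scale $t$. The length and the weight of a diagram are the sums over its chains and loops respectively. They are comparable up to a factor $7$. All diagrams below have length $O(1)$, so there are only $N^{O(1)}$ of them.

\begin{thm}[Local law]\label{thm:ll}
Let $\mu$ be $\eps$-mixing. Uniformly for $u\le1-t_0$ and $A\in\A$, with $t=1-u$,
\begin{equation}\label{eq:ll}
t^2\|G_t\|\prec1,\qquad t^{5/2}\|G_t[A]\|\prec1,\qquad t^3\tr G_t^3-1\prec d_0^{-0.7}.
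\end{equation}
If $\Gamma$ is a closed single-scale diagram with base scale $t$ and at least one $\nu$-line, then
\begin{equation}\label{eq:llexp}
\ee\,\Gamma\prec\delta .
\end{equation}
\end{thm}

\section{DBM calculations}\label{sec:dbm}

In this section we compute the stochastic differential of a diagram. Let $\Theta\ge1$ be an upper bound for the ratios $s/t$ of its scales. With $\hat A:=\sqrt t\,A/\eta$, the identities \eqref{eq:gue} become
\begin{equation}\label{eq:gue2}
\sum_A\mu_0(A)\,\hat AB\hat A=\tau(B),\qquad\sum_A\mu_0(A)\,\tau(\hat AB)\hat A=d^{-2}B .
\end{equation}

By an \emph{error sum} for $\Gamma$ we mean $d^{-2}$ times a linear combination of $O(1)$ diagrams $\Gamma'$ of the following form. Each $\Gamma'$ is obtained by cutting at most two chains of $\Gamma$ into pieces, adding chains without letters, and regrouping the chains into loops. Its weight exceeds that of $\Gamma$ by at most $C$ times the largest length of a chain of $\Gamma$. Its coefficient is a deterministic number of size $O(\Theta^C)$ times a product of factors $X_s^{-1}$.

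\begin{lem}\label{lem:contract}
Suppose that the two ends of a $\mu_0$-line of $\Gamma$ lie in different loops. Then $\Gamma$ equals an error sum in which this line is absent and all other letters are kept.
\end{lem}

\begin{proof}
We drop the index $s$. Differentiating \eqref{eq:formal} gives
\begin{equation}\label{eq:der}
\partial_A\bG=\bG(A-\dot\bz)\bG,\qquad\mathcal T\dot\bz=\tr(\bG A\bG^2+\bG^2A\bG),\qquad\mathcal Ty:=\tr(\bG y\bG^2+\bG^2y\bG),
\end{equation}
where $\dot\bz=\partial_A\bz$. The same formulas, with $A$ replaced by $xA$ for a new noncommuting variable $x$, describe how a chain depends on one marked letter.

The operator $\mathcal T$ acts on scalar series. It is $2\tr G^3$ times the identity plus an operator that raises the degree. It is therefore inverted by a Neumann series which is finite in each degree. Each step of this series uses at least one letter and contributes a trace of three chains divided by $\tr G^3$. After normalization this ratio is exactly $X_s^{-1}$ times a loop; this is the purpose of $\varkappa$ in \eqref{eq:loop}.

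It follows that a loop with a marked letter $A$ is a linear combination of terms $\tau(\hat AU)\times(\text{product of loops})$, where $U$ is a product of at least three normalized chains. Apart from the Neumann factors, at most $C$ normalizing factors change, and they cost $\Theta^C$. We apply this to both ends of the line and use the second identity in \eqref{eq:gue2}.
\end{proof}

\begin{prop}\label{prop:flow}
Every diagram satisfies
\begin{equation}\label{eq:flow}
\dd\Gamma=\big(-c\,\Gamma+\mathcal S\Gamma+\mathcal N\Gamma+\mathcal R\Gamma\big)\frac{\dd u}t+\frac1{\sqrt t}\sum_A\sqrt{\mu(A)}\,\nabla\Gamma(A)\,\dd B_A ,
\end{equation}
where the terms are as follows.
\begin{enumerate}
\item $\nabla\Gamma$ is a sum of diagrams obtained by inserting an open letter with measure $\mu$, and $\mathcal N\Gamma$ is a sum of diagrams obtained by inserting a $\nu$-line.
\item $\mathcal S\Gamma$ is a sum, with deterministic coefficients in $[0,1]$, of diagrams obtained by splitting a loop into two nontrivial loops. Splitting preserves the letters and the weight.
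\item $\mathcal R\Gamma$ is an error sum with the same letters as $\Gamma$.
\item The number $c$ does not depend on the letters, and $c\ge-n/2$ if $\Gamma$ has $n$ exceptional loops.
\end{enumerate}
In the single-scale case exceptional loops vanish, and for the remaining diagrams $c\ge0$ is a constant.
\end{prop}

\begin{proof}
We use It\^o's formula. The generator is $\frac12\sum\nu(A)\partial_A^2+\frac12\sum\mu_0(A)\partial_A^2$. By \eqref{eq:basic}, its first part gives $\mathcal N\Gamma$, and the martingale term has the stated form. It remains to compute the action of $L:=-\partial_s+\frac12\sum\mu_0(A)\partial_A^2$.

By \eqref{eq:der} and \eqref{eq:gue},
\begin{equation}\label{eq:LG}
L\bG=\bG y\bG+\mathcal E,\qquad y:=\tr\bG-L\bz,\qquad\mathcal E:=\sum_A\mu_0(A)\,\bG\big(\dot\bz\bG\dot\bz-A\bG\dot\bz-\dot\bz\bG A\big)\bG .
\end{equation}
We have $L\tr\bG^2=s^{-2}$. Since $\tr\bG^2=1/s$, we also have $\sum\mu_0(A)\tr(\bG A\bG)^2=s^{-2}$. Subtracting these identities gives
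\begin{equation}\label{eq:y}
\mathcal Ty=-\tr(\bG\mathcal E+\mathcal E\bG)-\sum_A\mu_0(A)\tr\big[(\partial_A\bG)^2-(\bG A\bG)^2\big].
\end{equation}
Every term of $\mathcal E$, and of the right side of \eqref{eq:y}, contains $\dot\bz$. So one copy of $A$ appears alone in a trace, and the sum over $A$ is evaluated by the second identity in \eqref{eq:gue2}. As in Lemma \ref{lem:contract}, the terms in which $L$ acts on a single chain form an error sum. The same is true when the two derivatives act on different loops, or when they act on two chains of one loop and produce a factor $\dot\bz$.

In the remaining terms, two chains $i<j$ of one loop are cut as $\alpha_i=\alpha_i'\alpha_i''$ and $\alpha_j=\alpha_j'\alpha_j''$, and the first identity in \eqref{eq:gue} gives
\begin{equation}\label{eq:split}
\tr\big(G_{s_i}[\alpha_i'']\cdots G_{s_j}[\alpha_j']\big)\,\tr\big(G_{s_j}[\alpha_j'']\cdots G_{s_i}[\alpha_i']\big).
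\end{equation}
The two traces contain $k+2$ chains in total, so the weight is preserved. The factor that multiplies $\tr$ in \eqref{eq:loop} is $t^{r/2}\eta^{k-3}s\eta_s$ if $k\ge3$, and $t^{r/2+1}$ if $k=2$. The smallest scale in each new trace is at least $s$. Hence the normalized coefficient of \eqref{eq:split} is at most $1/t$, and the terms with two nontrivial loops give $\mathcal S\Gamma$.

There are $k$ terms in which one trace is trivial. This trace is $\tr G_{s_i}G_{s_{i+1}}\le1/s$, with indices taken modulo $k$, and the other trace is the original one. Adding the time derivative of the normalizing factor, we find that the loop contributes to $c$ at least
\[
r/2+2(k-3)+(3-k)t/s\ge0\quad\text{if }k\ge3,\qquad r/2-1\quad\text{if }k=2 .
\]
In the single-scale case these are the exact contributions, and exceptional loops vanish by \eqref{eq:basic}.
\end{proof}

The mixing condition enters the proof of the local law only through the initial data.

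\begin{lem}\label{lem:init}
There is an even number $q$, depending only on $\eps$, such that at time $0$ every diagram satisfies $\|\Gamma\|=O(I(\Gamma))$. Here $I(\Gamma)$ is the smallest of the following values that applies: $1$ always; $\delta$ if $\Gamma$ has a $\nu$-line; $N^{-1}$ if $\Gamma$ has at least $q$ open letters; $N^{-10}$ if $\Gamma$ has at least $q$ $\nu$-lines.
\end{lem}

\begin{proof}
At time $0$ we have $G_s=s^{-1/2}$. Each chain is a linear combination of products of its letters, multiplied by traces of products of its letters, with coefficients $O(s^{-1/2})$. We may therefore replace $\Gamma$ by a product of normalized traces of products of letters. This is $O(1)$.

A $\nu$-line with both ends in one trace gives a factor $\delta$ by the second mixing condition. A $\nu$-line between two traces gives a factor $\delta$ by the first. For the same reason, and by \eqref{eq:gue},
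\begin{equation}\label{eq:init1}
\sum_A\mu_0(A)|\tr AU|^2\le N^{-2}\|U\|^2,\qquad\sum_A\mu(A)|\tr AU|^2=O(\delta)\|U\|^2 .
\end{equation}

Suppose that $\Gamma$ has $q$ $\nu$-lines. We apply Lemma \ref{lem:comb} with $p=\lceil24/\eps\rceil$, taking as vertices the $2q$ ends of these lines; this determines $q$. We sum first over the $p$ lines that the lemma provides, with all other letters fixed. In case (a) we obtain $O(\delta^{p/2})$ by \eqref{eq:init1}. In case (c) we obtain $O(\delta^p)$ by the second mixing condition. In case (b), let $S_1$ and $S_2$ be the products over the two intervals. If the lines occur in the same order, the sum of $S_1\otimes S_2$ over them is a product of bounded matrices and $p$ copies of $\sum\nu(A)A\otimes A$. If they occur in opposite orders, the same holds for $S_1\otimes S_2^T$ with $\sum\nu(A)A\otimes A^T$. Both $\Tr S_1S_2$ and $\Tr S_1\Tr S_2$ are linear functionals of either tensor, of norm at most $N^2$. So we obtain $O(N^2\delta^p)$. All three bounds are $O(N^{-10})$.

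Finally, suppose that $\Gamma$ has $q$ open letters. If one of them has measure $\mu_0$, then $\|\Gamma\|=O(N^{-1})$ by \eqref{eq:init1}. Otherwise we use, in the expression for $\|\Gamma\|^2$, the identity
\begin{equation}\label{eq:tensor}
\mu^{\otimes q}=\nu^{\otimes q}+\text{a signed sum of products of $\mu$ and $\mu_0$, each with at least one factor $\mu_0$}.
\end{equation}
The first term gives a diagram with $q$ $\nu$-lines, and the others have just been treated.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:univ}

In this section we assume Theorem \ref{thm:ll}. We fix $t:=t_*/(1+t_*)$ and $d:=Nt^3$. For a Hermitian matrix $V$ we set
\[
\xi_i(V):=N^{2/3}\big(\lambda_i(V)-z_t(V)+t^2/4\big).
\]
The definition \eqref{eq:z} gives the scaling relation
\begin{equation}\label{eq:scaling}
z_{c^2s}(cV)=c\,z_s(V),\qquad c>0 .
\end{equation}
Hence $\xi_i(\sqrt{1-t}\,H)=\sqrt{1-t}\,N^{2/3}(\lambda_i-E(H))+o(1)$, and it suffices to find the limit of $\xi_i(H_{1-t})$.

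For $0\le v\le1$ the measure $(1-v)\mu+v\mu_0$ is $\eps$-mixing, with the same constants as $\mu$. Theorem \ref{thm:ll} therefore applies to all these measures uniformly. Let $V^v$ be the matrix $H_{1-t}$ for this measure. We compare $V^0$ with $V^t$, which has a GUE component.

\subsection{Comparison}

Let $f\ge0$ be a smooth function that vanishes near $-\infty$ and is constant near $+\infty$. Set $F(V):=\exp(-\sum_if(\xi_i(V)))$. Convergence of the expectations of all such functionals implies convergence of the joint law of the top $k$ points.

\begin{lem}\label{lem:compare}
If $\eps_1$ is small enough, then $\ee F(V^0)-\ee F(V^t)\to0$.
\end{lem}

\begin{proof}
Gaussian integration by parts gives
\[
\frac{\dd}{\dd v}\ee F(V^v)=-\frac{1-t}2\,\ee\sum_A\nu(A)\,\partial_A^2F(V^v).
\]
Let $w:=t^2G_t$. Its eigenvalues satisfy $w_i>0$ and $\sum w_i^2=d$. We have $F=\exp(-\Tr h(w))$, where $h(y):=f(d^{2/3}(1/4-1/y))$. For large $N$, the function $h'$ is supported in $[3,5]$, and the first four derivatives of $h$ are $O(d^C)$. In particular $\|h'(w)\|_{\HS}=O(d^C)$.

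Write $b[\alpha]$ for the normalized chains of scale $t$. By \eqref{eq:basic}, $\sqrt t\,\partial_A\Tr h(w)=\Tr h'(w)b[A]$. In an eigenbasis of $w$,
\[
t\,\partial_A^2\Tr h(w)=2\Tr h'(w)b[AA]+\sum_{i,j}\frac{h'(w_i)-h'(w_j)}{w_i-w_j}\,|b[A]_{ij}|^2 .
\]
For $x,y\ge0$ we have
\[
\frac{h'(x)-h'(y)}{x-y}=\frac{h'(x)}x+\frac{h'(y)}y+O(d^Cxy),
\]
because the remainder vanishes on both axes and its mixed derivative is $O(d^C)$. The first two terms contribute $2\Tr h'(w)w^{-1}b[A]^2$. By the Cauchy--Schwarz inequality, $t\,|\sum_A\nu(A)\partial_A^2F|$ is therefore at most $O(d^C)$ times
\[
\Big\|\sum_A\nu(A)b[AA]\Big\|_{\HS}+\Big\|\sum_A\nu(A)b[A]^2\Big\|_{\HS}+\Big\|\sum_A\nu(A)b[A]\otimes b[A]\Big\|_{\HS}.
\]
The square of each norm is $d$ or $d^2$ times a closed single-scale diagram with two $\nu$-lines. By \eqref{eq:llexp}, the derivative in $v$ is $\prec t^{-1}d^C\delta^{1/2}$. We integrate over $v\le t$ and use $d\le N^{3\eps_1}$.
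\end{proof}

\subsection{Relaxation at the edge}

Let $t':=t(1-t)$. In law, $V^t=V+\sqrt{t'}\,W$, where $V=(1-t)H$ and $W$ is an independent GUE matrix. The relaxation theorem of \cite{LY} assumes bounds on the initial data in an interval of order one. Our local law concerns the edge only, so we use the following version. It is proved in Appendix \ref{a:gue} by the standard steepest descent method for the deformed GUE; compare \cite{Shc}.

\begin{lem}\label{lem:gue}
Let $V$ be deterministic, $s>0$ and $\sigma:=(\Tr G_s^3)^{1/3}$. If $\|G_s\|/\sigma\to0$, then the largest points among
\[
\frac N{s\sigma}\big(\lambda_i(V+\sqrt s\,W)-z_s-s\tr G_s\big)
\]
converge jointly to those of the Airy point process.
\end{lem}

By \eqref{eq:scaling} and \eqref{eq:ll}, the matrix $V=(1-t)H$ satisfies
\begin{equation}\label{eq:V}
s^2\|G_s\|\prec1,\qquad s^3\tr G_s^3-1\prec d^{-0.7},\qquad t'\le s\le t+t' .
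\end{equation}
The rescaling contributes a relative error $O(t)$, which is smaller than $d^{-0.7}$. The bounds hold for all $s$ simultaneously, since $G_s$ is monotone in $s$. For $s=t'$ we find $N/(s\sigma)=N^{2/3}(1+o(1))$ and $\|G_s\|/\sigma\prec d^{-1/3}$. So the points $N^{2/3}(\lambda_i(V^t)-E_0)$ have the Airy limit, where
\[
E_0:=z_{t'}(V)+t'\tr G_{t'}(V).
\]
It remains to compare the two centerings.

\begin{lem}\label{lem:center}
$N^{2/3}\big(z_t(V^t)-t^2/4-E_0\big)\to0$ in probability.
\end{lem}

\begin{proof}
Run a GUE Brownian motion from $V$ for time $t'$, while $s$ decreases at unit speed from $t+t'$ to $t$. At each moment the matrix has the law of $H_{1-s}$ for a mixture of $\mu$ and $\mu_0$. By \eqref{eq:ll}, the traces $m_k:=\tr G_s^k$ satisfy $m_k\prec t^{3-2k}$ for $k\ge2$, and $1/m_3\prec t^3$.

Consider $Z:=z_s+(s-t)m_1$. The constant terms of \eqref{eq:der}, \eqref{eq:LG} and \eqref{eq:y} give
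\[
\partial_Az_s=\frac{\tr G_s^3A}{m_3},\qquad\tr\mathcal E=-\frac{m_6}{N^2m_3}\prec\frac1{d^2},\qquad|y|\le\frac C{N^2}\Big(\frac{m_7}{m_3^2}+\frac{m_4m_6}{m_3^3}\Big)\prec\frac t{d^2}.
\]
The drift of $Z$ is $-y+(s-t)(y/s+\tr\mathcal E)\prec t/d^2$. Its quadratic variation grows at a rate of at most $CN^{-2}(m_6/m_3^2+t^2m_4)\prec t^3/d^2$. All these quantities are deterministically bounded by a power of $N$, so the bounds also hold in expectation. The total change of $Z$ is therefore $\prec t^2/d$ in $L^1$.

The final value of $Z$ is $z_t(V^t)$, and the initial value is $z_{t+t'}(V)+t'\tr G_{t+t'}(V)$. For the fixed matrix $V$, \eqref{eq:z} gives $\partial_sz_s=1/(2s^2m_3)$ and $\partial_sm_1=-s^{-1}\partial_sz_s$. So the initial value of $Z$ exceeds $E_0$ by
\[
\int_{t'}^{t+t'}\frac{s-t'}{2s^3m_3}\,\dd s .
\]
By \eqref{eq:V}, this differs from $t^2/4$ by an error $\prec t^2d^{-0.7}$. The claim follows because $N^{2/3}t^2=d^{2/3}$.
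\end{proof}

Lemmas \ref{lem:compare}, \ref{lem:gue} and \ref{lem:center} prove \eqref{eq:main}. To prove \eqref{eq:eth}, apply \eqref{eq:one} to $\sqrt{1-t}\,H$. By \eqref{eq:main}, its top $k$ eigenvalues lie within $t^2$ of $z_t$ with probability tending to one. On this event, with $c_A=\tr G_t^3A/\tr G_t^3$, the left side of \eqref{eq:eth} is at most $t^4\max_A\|G_t[A]\|$. This is $\prec t^{3/2}$ by \eqref{eq:ll}. \qed

\section{Diagrams with many lines}\label{sec:many}

We now turn to the local law. We first fix the parameters. Let $r_0$ be an absolute constant, specified after Lemma \ref{lem:scale}. A chain is \emph{short} if it has at most $r_0$ letters, and \emph{long} otherwise. With $q$ as in Lemma \ref{lem:init}, set
\[
\theta:=d_0^{-1/(4q)} .
\]
We then choose constants $\rho$, $J$, $r_1$, $R$ in this order. Each is sufficiently large depending on $\eps$, $\eps_1$ and the previous ones. Set
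\begin{equation}\label{eq:param}
K:=N^{1/(\rho R)},\qquad\Lambda:=N^{30/R},\qquad\Theta:=\Lambda^J .
\end{equation}
Any power of $K$, $\Lambda$ or $\Theta$ whose exponent does not depend on $R$ is an arbitrarily small power of $N$ once $R$ is large.

Let $T\le1-t_0$ be the largest time such that all of the following bounds hold on $[0,T]$.
\begin{enumerate}
\item[(K)] $\|H_u\|\le K$. For every base scale $t$, we have $|X_t-1|\le1/2$, and every short normalized chain $b$ of scale $t$ with $r$ letters satisfies
\[
\|b\|\le K^{1+r/2},\qquad\tau(b^*b)^{1/2}\le K^{r/2}.
\]
(For $r=0$ the last bound is an identity, by \eqref{eq:z}.)
\end{enumerate}
The next three bounds are imposed for every base scale $t$, for normalized chains with scales in $[t,\Theta t]$, and for all fixed values of the letters that are not mentioned.
\begin{enumerate}
\item[(E1)] If $b(A)$ and $b'(A)$ are short chains with one marked letter each, then $\sum\nu(A)\,b(A)\otimes b'(A)$ and $\sum\nu(A)\,b(A)\otimes b'(A)^T$ have norm at most $\theta$.
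\item[(E2)] A product of chains of total length at most $r_1$, containing one $\nu$-line, has norm at most $\theta$.
\item[(E3)] A diagram of length at most $4r_1$, containing one $\nu$-line, has modulus at most $\theta$.
\end{enumerate}
At time $0$ the chains in (K) are $O(1)$, and the quantities in (E1)--(E3) are $O(\delta)$, as in the first part of the proof of Lemma \ref{lem:init}. The ratios $s/t$ increase with time, so each condition is imposed on an initial interval of times. In the rest of this section we fix $u\le T$, and all arguments are deterministic.

\subsection{Change of scale}

First consider the scales with $a>2$, which (K) does not cover. For these, $\eta_s$ is comparable to $\sqrt s$, and $\tr G_s^3\ge s^{-3/2}$ by Jensen's inequality. Also $z_s-\lambda_N(H_u)\ge\sqrt s$ by \eqref{eq:z}. Hence $\|G_s\|\le2/\sqrt s$ if $\sqrt s\ge4K$, and otherwise $\|G_s\|\le\|G_{2-u}\|\le CK$. Together with (K), this shows that all scales satisfy
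\begin{equation}\label{eq:allscales}
X_s\ge1/3,\qquad\|G_s\|_{(s)}\le CK^2 .
\end{equation}

\begin{lem}\label{lem:scale}
Let $s<s'$ be scales with $\lambda:=s'/s\ge K$, and let $\alpha\ne\emptyset$. Then $G_s[\alpha]$ is a sum of $O(1)$ terms, each associated with a decomposition $\alpha=\alpha_1\cdots\alpha_n$ into nonempty strings, with the following properties.
\begin{enumerate}
\item The term is a product of chains and of traces of at least two chains, times a coefficient that does not depend on the letters. It contains each $G_{s'}[\alpha_i]$ once, and at most $Cn$ other chains, each equal to $G_s$ or $G_{s'}$.
\item As an $n$-linear map of the $G_{s'}[\alpha_i]$, from the norm $\|\cdot\|_{(s')}$ to the norm $\|\cdot\|_{(s)}$, the term has norm $O(\lambda^{C_0n})$. Here $C_0$ is an absolute constant.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\bG_s=M+Y$, $\bG_{s'}=M'+U$ and $\bz_{s'}-\bz_s=\Delta+y$, where $M$, $M'$ and $\Delta>0$ are the constant terms. Let $P:=1+\Delta M=(1-\Delta M')^{-1}$. The resolvent identity $\bG_s-\bG_{s'}=\bG_{s'}(\Delta+y)\bG_s$ and the normalization \eqref{eq:formal} give
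\begin{gather*}
Y=PUP+MyM+PQ,\qquad Q:=\Delta UY+UyM+M'yY+UyY,\\
y=-(2\tr M^3)^{-1}\tr\big(2MPUP+2MPQ+Y^2\big).
\end{gather*}
The expressions $Q$ and $Y^2$ are at least quadratic in $(U,Y,y)$. Iterating these equations therefore expresses $Y$ as a power series in $U$, in which a term of degree $n$ has at most $Cn$ other factors. This proves the first claim.

Since $M\ge M'$, we have $s^{-1}\ge\tr M^2-\tr M'^2\ge2\Delta\tr M'^3$. By \eqref{eq:allscales},
\begin{equation}\label{eq:Delta}
\Delta\le C\lambda^3\eta_s,\qquad(\tr M^3)^{-1}\le Cs\eta_s,\qquad\|M\|_{(s)}+\|M'\|_{(s)}\le C\lambda^2 .
\end{equation}
The second claim follows from \eqref{eq:holder} and $\|\cdot\|_{(s)}\le\|\cdot\|_{(s')}$, since the powers of $s$ and $\eta_s$ cancel in each of the three equations.
\end{proof}

We set $r_0:=\lceil4C_0\rceil$. The natural size of $\|G_s[\alpha]\|_{(s)}$ is $s^{-|\alpha|/2}$. Relative to this size, a term in Lemma \ref{lem:scale} is bounded by
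\begin{equation}\label{eq:step}
O(1)\prod_{i=1}^n\lambda^{C_0-|\alpha_i|/2}\Big(s'^{|\alpha_i|/2}\|G_{s'}[\alpha_i]\|_{(s')}\Big),
\end{equation}
and $\lambda^{C_0-|\alpha_i|/2}\le\lambda^{-|\alpha_i|/4}$ whenever $G_{s'}[\alpha_i]$ is long.

\begin{lem}\label{lem:long}
For every scale $s$ and every string with $|\alpha|=O(1)$,
\[
s^{|\alpha|/2}\|G_s[\alpha]\|_{(s)}\le K^{C(1+|\alpha|)} .
\]
\end{lem}

\begin{proof}
Suppose $a>2$. Solving \eqref{eq:formal} degree by degree writes $G_s[\alpha]$ as a sum of $O(1)$ terms, each with at most $C(1+|\alpha|)$ factors $G_s$ and $(\tr G_s^3)^{-1}$. The bound follows from $\|G_s\|\le CK^2s^{-1/2}$, $\tr G_s^3\ge s^{-3/2}$ and homogeneity.

Suppose $a\le2$. Short chains are covered by (K). To a long chain we apply Lemma \ref{lem:scale} with a scale $s'\in[Ks,4Ks]$. We repeat this for the long chains that appear, until their scales have $a>2$. This takes $O(1)$ rounds. In \eqref{eq:step}, a chain that is expanded further costs nothing, and a chain with $r\ge1$ letters that is not expanded costs $K^{Cr}$.
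\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:many}
Let $\Gamma$ be a diagram with scales in $[t,\Theta t]$ and length at most $\rho^2R$. If $\Gamma$ has at least $R$ $\nu$-lines, then $\|\Gamma\|\le N^{-20}$.
\end{prop}

\begin{proof}
We keep $R$ of the $\nu$-lines and fix all other letters. It suffices to bound the resulting expression by $O(N^{-30})$.

{\it Step 1: reduction to short chains.} We apply Lemma \ref{lem:scale}, with $s'\in[\Lambda s,4\Lambda s]$, to every long chain of scale $s\le\Theta t/(4\Lambda)$, and repeat until no such chain is left. After at most $J$ rounds, $\Gamma$ is a sum of $O(1)$ terms with scales in $[t,\Theta t]$. Consider one term, and let $r$ be the number of its letters that lie in long chains.

We first estimate the term by \eqref{eq:loopbd} and \eqref{eq:step}. A letter in a chain of $\Gamma$ of scale $s$ gains $(t/s)^{1/2}$ in \eqref{eq:loopbd}. It gains a further $\lambda^{-1/4}$ in each round after which it is still in a long chain. So each of the $r$ letters gains at least $(4\Lambda/\Theta)^{1/4}$. By Lemma \ref{lem:long}, the losses are at most $\Lambda^C$ per unit of length of $\Gamma$. The term is therefore $O(\Lambda^{C\rho^2R-Jr/4})$. If $r\ge R/2$, this is $O(\Lambda^{-R})=O(N^{-30})$, provided that $J$ is large depending on $\rho$.

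Suppose now that $r<R/2$. Then at least $R/2$ of our lines have both ends in short chains. We keep these lines and fix the letters of the others. We write the term as a coefficient times a product of traces $\tau(b_1\cdots b_k)$, $k\ge2$, of normalized chains. Their total length is at most $CJ\rho^2R$. By \eqref{eq:Delta}, the coefficient is at most $\Theta^C$ per unit of length. We use the submultiplicative norm
\[
\tn B:=\max\big(\|B\|,\ \tau(B^*B)^{1/2}\big),
\]
for which $|\tau(B_1\cdots B_k)|\le\prod\tn{B_i}$ when $k\ge2$. By Lemma \ref{lem:long}, $\tn b$ is at most $K^C$ per unit of length. In view of \eqref{eq:param}, the product of all these bounds is at most $N^D$, where $D$ depends on $\rho$ and $J$ but not on $r_1$ or $R$.

{\it Step 2: extraction of small factors.} Choose $p$ so that $\theta^{p/4}\le N^{-D-32}$. We apply Lemma \ref{lem:comb}, with the traces as sequences and the chains as vertices. The ratio of the total length to the number of lines is at most $CJ\rho^2$. The lemma therefore determines a value of $r_1$ that does not depend on $R$, and it applies when $R$ is large. We sum first over the $p$ lines that it provides, with all other letters fixed. In each of the three cases we show that the term is $O(N^{D+2}\theta^{p/4})$.

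In case (a), each of the $p$ selected traces has the form $\tau(b(A)U)$. Here $b$ is short and $U$ is a product of one or more chains. Let $\Pi$ be the product of the norms $\tn\cdot$ of these chains. By \eqref{eq:der}, applied to the marked letter of $b$, and by \eqref{eq:gue2},
\[
\sum_A\mu_0(A)|\tau(b(A)U)|^2=O\big(d^{-2}\Theta^C\Pi^2\big)=O(\theta\,\Pi^2).
\]
The same sum against $\nu$ equals $(\tau\otimes\tau)(\mathcal D\,(U\otimes U^*))$, where $\mathcal D:=\sum\nu(A)\,b(A)\otimes b(A)^*$. If $U$ contains at least two chains, then $\tau(|U|)\le\Pi$, and (E1) bounds this sum by $\theta\,\Pi^2$. If $U$ is a single chain, we use the Cauchy--Schwarz inequality and the bound $(\tau\otimes\tau)(\mathcal D^*\mathcal D)\le2\theta$, which follows from (E3). Since $|\nu|\le\nu+2\mu_0$, in both cases
\[
\sum_A|\nu(A)|\,|\tau(b(A)U)|=O(\theta^{1/4}\Pi).
\]
The other ends of the $p$ lines lie in traces that were not selected, and we bound those traces uniformly in the letters. This gives the factor $\theta^{p/4}$.

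In case (b), let $S_1$ and $S_2$ be the products of the chains in the two intervals. As in Lemma \ref{lem:init}, the sum of $S_1\otimes S_2$ or of $S_1\otimes S_2^T$ over the $p$ lines factorizes, and $p$ of the factors have the form (E1). Taking the traces costs at most $N^2$. This gives the factor $N^2\theta^p$.

In case (c), the sums over the $p$ lines produce $p$ disjoint blocks $F$ of the form (E2). If a block is an entire trace, then $|\tau(F)|\le\theta$ by (E3). Otherwise it is one of at least two factors in its trace. We have $\|F\|\le\theta$ by (E2) and $\tau(F^*F)\le2\theta$ by (E3), so $\tn F\le(2\theta)^{1/2}$. This gives the factor $\theta^{p/2}$.
\end{proof}

\section{Local law}\label{sec:ll}

\subsection{Solution of the hierarchy}

Fix a base scale $t$ and a deterministic time $u_*\le1-t_0$. In this subsection $d$ denotes its value at time $u_*$. All scales are assumed to lie in $[t,\Theta t]$ up to that time. We write
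\[
\|\Gamma\|_*:=\sup_{u\le u_*\wedge T}\|\Gamma\|,\qquad\zeta:=N^{C/\rho}=K^{CR}.
\]
The constant in $\zeta$ may change from line to line, and we take $\rho$ so large that always $\zeta\le d_0^{1/100}$. We consider two classes of diagrams, and attach a number $B$ to each diagram.
\begin{enumerate}
\item[(I)] Diagrams of weight at most $CR$ with at most $4qr_1$ fixed letters. Here $B:=1$.
\item[(II)] Single-scale diagrams of weight $\omega\le C\rho R$ whose long chains have total length at most $CR$. Here $B:=K^\omega$.
\end{enumerate}
In both classes we have the a priori bound
\begin{equation}\label{eq:apriori}
\|\Gamma\|_*\le\zeta B .
\end{equation}
For class (I) this follows from \eqref{eq:loopbd} and Lemma \ref{lem:long}. For class (II) we bound two chains of each loop in $L^2(\tau)$ and the others in operator norm. By (K) this gives $K$ raised to the weight of the loop, and the long chains cost at most $\zeta$ in total.

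\begin{prop}\label{prop:hier}
Let $I=I(\Gamma)$ be as in Lemma \ref{lem:init}. Let $\Phi:=\zeta$ in class (I) and $\Phi:=1$ in class (II).
\begin{enumerate}
\item In either class, $\|\Gamma\|_*\prec\Phi I+\zeta Bd^{-1}$.
\item If $\Gamma$ is closed, then $\|\Gamma\|_*\prec\Phi I+\zeta I^{1/2}d^{-1}+\zeta Bd^{-3/2}$.
\item Let $\Gamma$ be closed, of class (I), and have only $\nu$-lines. If its loops can be divided into two groups that are joined by at least $q$ lines, then $\|\Gamma\|_*\prec\zeta d^{-5/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: exceptional loops.} These are the only unstable terms in \eqref{eq:flow}, and they occur only in class (I). We first bound their number. By (E3) and Lemma \ref{lem:contract}, an exceptional loop $\ell(A)$ satisfies $\sum_A(\mu+\mu_0)(A)|\ell(A)|^2\le2\theta$. Suppose that a diagram has more than $n_0:=4qr_1+n_1$ exceptional loops. Then at least $n_1/2$ of them depend on distinct letters that are not fixed. We apply the last bound to these loops and the a priori bound to the others, and obtain $\|\Gamma\|_*=O(\zeta\theta^{n_1/4})$. We fix $n_1$, independently of $R$, so that this is at most $N^{-10}$.

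Next, let $h$ be the largest of the differences $s-t$ for the scales of $\Gamma$. It is constant in time. By \eqref{eq:basic} and the resolvent identity,
\[
\tr G_s[A]G_{s'}=(z_s-z_{s'})\tr G_s[A]G_sG_{s'} .
\]
As in the proof of \eqref{eq:Delta}, we have $|z_s-z_{s'}|\le|s^{-1}-s'^{-1}|/(2\tr G_{\max(s,s')}^3)\le C\eta h/t$ when $h\le t$. So while $t\ge\Lambda h$, an exceptional loop is equal to $O(\Lambda^{-1})$ times a loop with three chains and the same letter. We call this operation a \emph{replacement}. For later times we use the weight function
\[
\varphi(u):=\max(1,\Lambda h/t)^{n_0}\le(\Lambda\Theta)^{n_0}\le\zeta .
\]
In class (II) we have $\varphi=1$.

{\it Step 2: iteration.} Let $Y$ take values in a Hilbert space, and suppose that $\dd Y=(-\gamma Y+S)\dd u+\dd M$ with a scalar $\gamma\ge0$ and $M(0)=0$. Duhamel's formula and an integration by parts give
\[
\sup\|Y\|\le\|Y(0)\|+\int\|S\|\,\dd u+2\sup\|M\| .
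\]
We apply this to $Y=\Gamma/\varphi$, stopped at $u_*\wedge T$. If $\Gamma$ has no exceptional loop, then $\gamma\ge0$ at all times by Proposition \ref{prop:flow}. If it has between $1$ and $n_0$ exceptional loops, then $\gamma\ge0$ once $t<\Lambda h$, and up to that time we use a replacement. We bound $M$ by the Burkholder--Davis--Gundy inequality in Hilbert space, and use $\int\dd u/t\le\log N$. Writing $\mathfrak n(\Gamma):=\sup\|\Gamma\|/\varphi$, we obtain
\begin{equation}\label{eq:rec}
\mathfrak n(\Gamma)\prec I(\Gamma)+\Lambda^{-1}\mathfrak n(\Gamma^{\rm rep})+\mathfrak n(\mathcal S\Gamma)+\mathfrak n(\mathcal N\Gamma)+\mathfrak n(\nabla\Gamma)+\mathfrak n(\mathcal R\Gamma).
\end{equation}
This means that deterministic $\prec$ bounds for the terms on the right imply the corresponding bound on the left. The term with the replaced diagram $\Gamma^{\rm rep}$ is absent if there is no exceptional loop.

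We iterate \eqref{eq:rec} on all diagrams on its right side except those in $\mathcal R\Gamma$. We stop in the following cases.
\begin{itemize}
\item The diagram has $R$ $\nu$-lines, or has more than $n_0$ exceptional loops, or was reached through $R$ replacements. Its contribution is $\prec N^{-10}$, by Proposition \ref{prop:many}, by Step 1, or by \eqref{eq:apriori} and $\Lambda^{-R}=N^{-30}$.
\item The diagram has an open letter with measure $\mu_0$.
\item The diagram has $R$ open letters with measure $\mu$. We apply \eqref{eq:tensor}, with $R$ in place of $q$, to its squared norm. The first term is at most $N^{-20}$ by Proposition \ref{prop:many}. The others are squared norms of the same diagram with some measures changed to $\mu_0$, and belong to the previous case.
\end{itemize}
We call the diagrams met in this procedure \emph{descendants} of $\Gamma$. Their weight exceeds that of $\Gamma$ by at most $3R$. A splitting preserves the weight and increases the number of loops, and every loop has weight at least $1/2$. Hence the procedure ends after $O(1)$ steps. A new long chain must contain an inserted letter, so the descendants stay in the class of $\Gamma$, with a larger constant $C$. The length condition of Proposition \ref{prop:many} holds because $\rho$ is large. Descendants keep the lines and open letters of $\Gamma$, so $I$ does not increase. We conclude that
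\begin{equation}\label{eq:master}
\|\Gamma\|_*\prec\Phi\,(I+\Xi),
\end{equation}
provided that $\|\mathcal R\Gamma'\|_*\prec\Xi$ for all descendants $\Gamma'$, and $\|\Gamma''\|_*\prec\Xi$ for all descendants $\Gamma''$ that have an open letter with measure $\mu_0$.

{\it Step 3: proof of the first two claims.} By \eqref{eq:apriori} and \eqref{eq:allscales}, $\|\mathcal R\Gamma'\|_*\prec\zeta Bd^{-2}$. The quantity $\|\Gamma''\|^2$ is a closed diagram made of $\Gamma''$ and its complex conjugate, in which a $\mu_0$-line joins two different loops. By Lemma \ref{lem:contract},
\begin{equation}\label{eq:double}
\|\Gamma''\|^2\le\zeta d^{-2}\sum|\Gamma^\sharp| .
\end{equation}
The sum runs over $O(1)$ closed diagrams, whose weight is at most twice that of $\Gamma$ plus $CR$. The proof of \eqref{eq:apriori} bounds them by $\zeta B^2$. So we may take $\Xi=\zeta Bd^{-1}$ in \eqref{eq:master}, which proves the first claim.

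Now let $\Gamma$ be closed. The diagrams $\Gamma^\sharp$ have at least as many $\nu$-lines as $\Gamma$. The first claim applies to them; in class (I) they may have $8qr_1$ fixed letters, which only changes $n_0$. It gives $\|\Gamma^\sharp\|_*\prec\zeta(I+B^2d^{-1})$. Inserting this in \eqref{eq:double} and \eqref{eq:master} proves the second claim.

{\it Step 4: proof of the third claim.} Here $I=N^{-10}$. The diagrams in $\mathcal R\Gamma'$ have at least $q$ $\nu$-lines, so the first claim gives $\|\mathcal R\Gamma'\|_*\prec\zeta d^{-3}$.

The operations that produce descendants never merge loops, so each $\Gamma''$ still consists of two groups. Let $\mathbf A$ denote the letters of the lines between the groups; there are at least $q$ of them. Then
\[
\Gamma''=\sum_{\mathbf A}\nu(\mathbf A)\,\Gamma_1(\mathbf A,\mathbf A_1)\,\Gamma_2(\mathbf A,\mathbf A_2),
\]
where $\mathbf A_1$ and $\mathbf A_2$ are the open letters of the two groups. We may assume that $\mathbf A_1$ contains a letter with measure $\mu_0$. Let $\mathcal J(\mathbf A,\mathbf A')$ be the integral of $\Gamma_1(\mathbf A,\mathbf A_1)\overline{\Gamma_1(\mathbf A',\mathbf A_1)}$ over $\mathbf A_1$. Since $|\nu|\le\mu+\mu_0$, the Cauchy--Schwarz inequality gives
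\[
\|\Gamma''\|^2\le\|\mathcal J\|\,\|\Gamma_2\|^2 ,
\]
where $\mathbf A$ and $\mathbf A'$ are now regarded as open letters with measure $\mu+\mu_0$. The diagram $\Gamma_2$ has at least $q$ open letters, so $\|\Gamma_2\|_*\prec\zeta d^{-1}$ by the first claim. By Lemma \ref{lem:contract}, $\mathcal J$ is an error sum whose diagrams also have at least $q$ open letters, so $\|\mathcal J\|_*\prec\zeta d^{-3}$. Hence $\|\Gamma''\|_*\prec\zeta d^{-5/2}$, and \eqref{eq:master} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ll}}

We show that, with overwhelming probability, all the bounds that define $T$ hold on $[0,T]$ with room to spare. By continuity this implies $T=1-t_0$. For each quantity we apply Proposition \ref{prop:hier} with $O(\log N)$ values of $u_*$, chosen so that $d$ changes by at most a factor $2$ between consecutive ones. We then take a union bound over the $N^{O(1)}$ quantities.

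{\it The bounds (E1)--(E3).} The first claim of Proposition \ref{prop:hier} bounds the diagrams in (E3) by $\zeta(\delta+d_0^{-1})$, which is much smaller than $\theta$. If $F$ is a product as in (E2), then $\tau((F^*F)^{q/2})$ is, up to the factor $\varkappa\ge1$, a closed diagram with $q$ $\nu$-lines. By the second claim,
\[
\|F\|^q\le d\,\tau\big((F^*F)^{q/2}\big)\prec\zeta d^{-1/2}.
\]
If $\mathcal D$ is one of the tensors in (E1), then $(\tau\otimes\tau)((\mathcal D^*\mathcal D)^{q/2})$ consists of two loops joined by $q$ $\nu$-lines. (A trace of transposed matrices is the trace of the reversed product.) By the third claim,
\[
\|\mathcal D\|^q\le d^2\,(\tau\otimes\tau)\big((\mathcal D^*\mathcal D)^{q/2}\big)\prec\zeta d^{-1/2}.
\]
In both cases the right side is at most $d_0^{-0.49}$, whereas $\theta^q=d_0^{-1/4}$.

{\it The chains in (K).} Let $b$ be a short chain of scale $t$ with $r$ letters. Since $R$ is large, there is an even $p$ such that
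\[
d^{1.3}\le K^{p(1+r/2)}\le d^{1.4}.
\]
The loop $\tau((b^*b)^{p/2})$ is of class (II), with $B\le d^{1.4}$. By the second claim it is $\prec1$. Hence $\|b\|\prec d^{1/p}\le K^{(1+r/2)/1.3}$. For $r\ge1$ the same claim gives $\tau(b^*b)\prec1$.

{\it The remaining bounds in (K).} The noncommutative Khintchine inequality and Doob's inequality give $\sup_u\|H_u\|\prec1$. For $\Gamma=X_t$ we have $c=0$ and $\mathcal S\Gamma=0$ in \eqref{eq:flow}. By Lemma \ref{lem:contract}, $\|\nabla X_t\|^2$ is a sum of closed diagrams with a $\nu$-line, plus an error sum. The same is true of $\mathcal NX_t+\mathcal RX_t$. By the second claim and $\delta\le d_0^{-2}$, both quantities are $\prec\zeta d_0^{-3/2}$. Since $X_t=1$ at time $0$,
\[
\sup_{u\le T}|X_t-1|\prec\zeta d_0^{-3/4}\le d_0^{-0.7}.
\]

We conclude that $T=1-t_0$ with overwhelming probability. For the scale $t=1-u$ we have $\eta=t^2$. Since $R$ can be taken arbitrarily large, \eqref{eq:ll} follows.

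It remains to prove \eqref{eq:llexp}. We work with the single scale $t=1-u$, and enlarge the class of closed diagrams by allowing factors $X_t^{-1}$. Because $c=0$ and $\mathcal SX_t=0$, It\^o's formula and Lemma \ref{lem:contract} show that the drift in \eqref{eq:flow} keeps its form for this class. All these quantities are deterministically bounded by powers of $N$, since $\|G_t\|\le(N/t)^{1/2}$ and $\tr G_t^3\ge t^{-3/2}$. We may therefore take expectations without stopping:
\[
|\ee\Gamma(u)|\le|\Gamma(0)|+\int_0^u\big(|\ee\mathcal S\Gamma|+|\ee\mathcal N\Gamma|+|\ee\mathcal R\Gamma|\big)\frac{\dd u'}{1-u'} .
\]
We iterate this inequality on all three terms. We stop when a diagram has $R$ $\nu$-lines, or when $\lceil3/\eps_1\rceil$ factors $d^{-2}$ have been collected. If $R$ is large compared with the length of $\Gamma$, all lengths are at most $CR/\eps_1$. For $\rho$ large, Proposition \ref{prop:many} then applies, and Lemma \ref{lem:long} bounds every diagram by $N$. Thus the stopped terms are $O(N^{-10})$ with overwhelming probability, and hence in expectation. Every diagram that occurs has a $\nu$-line, so its initial value is $O(\delta)$. Each of the $O(1)$ time integrals costs a factor $\log N$. This proves \eqref{eq:llexp}. \qed

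\appendix

\section{A combinatorial lemma}

Consider finitely many finite sequences of vertices. Each vertex has a length, which is at least $1$. A line joins two vertices, which may coincide.

\begin{lem}\label{lem:comb}
Given $p$, $r_0$ and $\kappa$, there are $r_1$ and $q$ with the following property. Suppose that there are $\ell\ge q$ lines, that each vertex carries at most $r_0$ ends of lines, and that the total length is at most $\kappa\ell$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There are $p$ sequences, each containing one end of a line whose other end lies outside all $p$ of them.
\item[(b)] There are two intervals, which are either two of the sequences or the two parts into which one sequence is cut, and $p$ lines joining them. The ends of these lines lie in $2p$ distinct vertices, and they occur in the same order or in opposite orders in the two intervals.
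\item[(c)] There are $p$ disjoint intervals of length at most $r_1$, each containing both ends of a line.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w:=2r_0p^2$. If two intervals as in (b) are joined by more than $w$ lines, then $p^2$ of these lines have their ends in distinct vertices. The Erd\H{o}s--Szekeres theorem on monotone subsequences then gives (b). Assume that this does not happen.

Suppose that at least $\ell/2$ lines join different sequences. These lines meet at least $(\ell/2w)^{1/2}$ sequences, which is at least $3p$ if $q$ is large. For each of these sequences, choose one such line. The chosen lines form a graph on the sequences in which no subgraph has more edges than vertices. Such a graph is $3$-colorable, and its largest color class gives (a).

Otherwise at least $\ell/2$ lines have both ends in one sequence. Each of them spans an interval, and each vertex lies in at most $w':=2w+r_0$ of these spans. The sum of the lengths of the spans is at most $w'\kappa\ell$. So at least $\ell/4$ spans have length at most $r_1:=4w'\kappa$. Each of these meets at most $r_1w'$ spans. If $q\ge4pr_1w'$, a greedy selection gives (c).
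\end{proof}

\section{The deformed GUE}\label{a:gue}

We prove Lemma \ref{lem:gue}. Let $v_j$ be the eigenvalues of $V$ and $S:=s/N$. By \cite{BrH,Joh}, the eigenvalues of $V+\sqrt s\,W$ form a determinantal process with kernel
\[
\mathcal K(x,y)=\frac1{(2\pi\ii)^2S}\oint\dd\omega'\int\dd\omega\ \frac{e^{((\omega-y)^2-(\omega'-x)^2)/2S}}{\omega-\omega'}\prod_j\frac{\omega-v_j}{\omega'-v_j}.
\]
Here $\omega'$ encircles the $v_j$ counterclockwise, and $\omega$ runs upward on a vertical line to the right of that contour.

Let $h_j:=1/(\sigma(z_s-v_j))$. Then $\sum h_j^3=1$ and $\max h_j\to0$, and $\sum h_j^2=1/(S\sigma^2)$ by \eqref{eq:z}. Substitute $\omega=z_s+\beta/\sigma$, $\omega'=z_s+\beta'/\sigma$, and $x=z_s+s\tr G_s+S\sigma\xi$, $y=z_s+s\tr G_s+S\sigma\xi'$. Up to a conjugation, the rescaled kernel is
\[
\frac1{(2\pi\ii)^2}\iint\frac{e^{\Psi(\beta)-\beta\xi'-\Psi(\beta')+\beta'\xi}}{\beta-\beta'}\,\dd\beta\,\dd\beta',\qquad\Psi(\beta):=\sum_j\Big(\log(1+\beta h_j)-\beta h_j+\frac{\beta^2h_j^2}2\Big).
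\]
We have $\Psi(\beta)\to\beta^3/3$ locally uniformly. We deform the $\beta$ contour to the rays $\arg\beta=\pm\pi/3$, $|\beta|\ge1$, joined by the unit arc through $1$. We deform the $\beta'$ contour to the rays $\arg\beta'=\pm4\pi/5$, $|\beta'|\ge1$, joined by the unit arc through $-1$. The Gaussian factors justify this, and the poles $-1/h_j$ are not crossed. On a ray,
\[
\frac{\dd}{\dd r}\operatorname{Re}\Psi(re^{\ii\vartheta})=\sum_j\frac{h_j^3r^2(\cos3\vartheta+rh_j\cos2\vartheta)}{|1+rh_je^{\ii\vartheta}|^2}.
\]
Both cosines are negative for $\vartheta=\pm\pi/3$, and both are positive for $\vartheta=\pm4\pi/5$. In each case the modulus of the derivative is at least $r^2/(C(1+r))$. The integrand therefore has Gaussian decay, uniformly in $N$. By dominated convergence, the kernel converges to the Airy kernel. Since $\operatorname{Re}\beta\ge1/2$ and $\operatorname{Re}\beta'\le-1/2$, the kernel is $O(e^{-(\xi+\xi')/2})$ when $\xi$ and $\xi'$ are bounded below. Hadamard's inequality then gives convergence of the Fredholm determinants on right half-lines, which proves the lemma. \qed

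\section{Verification of the mixing condition}\label{a:ex}

We prove Corollary \ref{cor:ex}. In the first case, Carath\'eodory's theorem provides a measure $\mu_0$, on at most $N^4+1$ points of the support of $A_1$, with the same second moments as $A_1$. It satisfies \eqref{eq:gue}. Let $\A$ consist of these points and of $A_1,\dots,A_m$, and let $\mu$ be the empirical measure of the $A_k$. Conditionally on the $A_k$, the matrix $H$ has the law \eqref{eq:model}.

The matrix Hoeffding inequality \cite{Tro} implies that an average of $m$ independent centered matrices, of norm $O(1)$ and dimension $N^{O(1)}$, has norm $\prec m^{-1/2}$. This gives the first mixing condition. For the second, we condition on the at most $k$ samples that occur in the product of letters. Their own terms contribute $O(1/m)$, and the same inequality applies to the other terms. A union bound over the $N^{O(1)}$ products shows that $\mu$ is $\min(1,\eps/3)$-mixing with overwhelming probability. We may thus apply Theorem \ref{thm:main} conditionally on the $A_k$. Note that its proof uses the second condition only for boundedly many $k$ at a time.

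In the second case, let $\mu_0$ be the uniform measure on Pauli strings. The tensor $P\otimes P^T$ acts on matrices by $B\mapsto PBP$. The Pauli strings $Q$ form an orthogonal basis of eigenvectors for this map, with eigenvalues $\chi(P,Q)$. Moreover $P\otimes P=\chi_0(P)\,P\otimes P^T$. The $\mu_0$-average of $\chi(P,Q)$ is $\mathbf 1_{Q=I}$, and that of $\chi_0(P)\chi(P,Q)$ is $\pm1/N$. This gives the first mixing condition, with exponent $\min(1,\eps)$. The second follows because a product of Pauli strings is a Pauli string times a phase. \qed

\begin{thebibliography}{99}
\small
\bibitem{AEKS} J.~Alt, L.~Erd\H{o}s, T.~Kr\"uger and D.~Schr\"oder. Correlated random matrices: band rigidity and edge universality. {\it Ann. Probab.} 48, 2020.
\bibitem{Alt} A.~Altland, K.~W.~Kim, T.~Micklitz, M.~Rezaei, J.~Sonner and J.~J.~M.~Verbaarschot. Quantum chaos on edge. arXiv:2403.13516.
\bibitem{BBvH} A.~S.~Bandeira, M.~T.~Boedihardjo and R.~van Handel. Matrix concentration inequalities and free probability. {\it Invent. Math.} 234, 2023.
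\bibitem{BKNPW} A.~S.~Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
\bibitem{BKM} A.~Basu, P.~K.~Kothari and S.~Midha. Sharp bounds on ground state energy of the SYK model. arXiv:2607.27185.
\bibitem{BC} L.~Benigni and G.~Cipolloni. Local law and delocalization for the Sachdev--Ye--Kitaev model. arXiv:2608.03771.
\bibitem{BH} P.~Bourgade and J.~Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BrH} E.~Br\'ezin and S.~Hikami. Correlations of nearby levels induced by a random potential. {\it Nuclear Phys. B} 479, 1996.
\bibitem{CDBBT} C.-F.~Chen, A.~M.~Dalzell, M.~Berta, F.~G.~S.~L.~Brand\~ao and J.~A.~Tropp. Sparse random Hamiltonians are quantumly easy. arXiv:2302.03394.
\bibitem{CEH} G.~Cipolloni, L.~Erd\H{o}s and J.~Henheik. Eigenstate thermalisation at the edge for Wigner matrices. arXiv:2309.05488.
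\bibitem{DKS} M.~Ding, R.~King and T.~Schuster. Classical algorithms for sparse random Hamiltonians via free probability. arXiv:2611.33128.
\bibitem{EYY} L.~Erd\H{o}s, H.-T.~Yau and J.~Yin. Rigidity of eigenvalues of generalized Wigner matrices. {\it Adv. Math.} 229, 2012.
\bibitem{He} Y.~He. Free energy and spectral edge of the SYK model. arXiv:2607.18998.
\bibitem{HK} Y.~He and A.~Knowles. Fluctuations of extreme eigenvalues of sparse Erd\H{o}s--R\'enyi graphs. arXiv:2005.02254.
\bibitem{HL} J.~Huang and B.~Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. {\it Probab. Theory Related Fields} 175, 2019.
\bibitem{HLY} J.~Huang, B.~Landon and H.-T.~Yau. Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H{o}s--R\'enyi graphs. arXiv:1712.03936.
\bibitem{HMY} J.~Huang, T.~McKenzie and H.-T.~Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
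\bibitem{HY} J.~Huang and H.-T.~Yau. Edge universality of sparse random matrices. arXiv:2206.06580.
\bibitem{Joh} K.~Johansson. Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices. {\it Comm. Math. Phys.} 215, 2001.
\bibitem{LY} B.~Landon and H.-T.~Yau. Edge statistics of Dyson Brownian motion. Preprint, 2017.
\bibitem{Lee} J.~Lee. Higher order fluctuations of extremal eigenvalues of sparse random matrices. arXiv:2108.11634.
\bibitem{Shc} T.~Shcherbina. On universality of local edge regime for the deformed Gaussian unitary ensemble. {\it J. Stat. Phys.} 143, 2011.
\bibitem{vSW} P.~von Soosten and S.~Warzel. Non-ergodic delocalization in the Rosenzweig--Porter model. {\it Lett. Math. Phys.} 109, 2019.
\bibitem{Sos} A.~Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. {\it Comm. Math. Phys.} 207, 1999.
\bibitem{TW} C.~A.~Tracy and H.~Widom. Level-spacing distributions and the Airy kernel. {\it Comm. Math. Phys.} 159, 1994.
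\bibitem{Tro} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. {\it Found. Comput. Math.} 12, 2012.
\bibitem{YaY} F.~Yang and J.~Yin. Delocalization of random band matrices at the edge. arXiv:2505.11993.
\bibitem{YY} H.-T.~Yau and J.~Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}

\end{document}
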